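# A power law for the Favard length of all homogeneous self-similar sets of dimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset\mathbb R^d$ be generated by $L$ similarities of ratio $1/L$ with a common linear part, and suppose that $E$ does not lie in a line. We prove that the Favard length of the $L^{-n}$-neighbourhood of $E$ is $O(n^{-p})$ for some $p>0$. No arithmetic or separation condition is needed. One may take any $p<1/4$ for the four-corner Cantor set and any $p<1/2$ for the one-dimensional Sierpiński gasket.

## 1. The problem and the results

Let $d,L\ge2$, let $O$ be an orthogonal $d\times d$ matrix, and put $T=O/L$. Let $A$ be a list of $L$ vectors in $\mathbb R^d$, with repetitions allowed. Let $E$ be the nonempty compact set satisfying
$$E=\bigcup_{a\in A}T(E+a).$$
Write $E(r)$ for its $r$-neighbourhood. The *Favard length* of a set $X$ is
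$$\operatorname{Fav}(X)=\int_{S^{d-1}}|\{\theta\cdot x:x\in X\}|\,d\sigma(\theta),$$
where $\sigma$ is the uniform probability measure. The Buffon needle problem asks how fast $\mathcal F_n=\operatorname{Fav}(E(L^{-n}))$ decays. A central open question has been whether a power law $\mathcal F_n\le Cn^{-p}$ holds for general non-collinear $A$, already when $d=2$ and $O=I$; see the survey [Ł].

### Previous results

The following are known for $O=I$.

- Mattila [Ma] proved $\mathcal F_n\ge c/n$ under the open set condition. Peres and Solomyak [PS] gave the first quantitative upper bound.
- Nazarov, Peres and Volberg [NPV] proved a power law for the four-corner set, with any $p<1/6$.
- Power laws followed for the gasket [BV1], for product sets with a tiling property [ŁZ], and for planar sets with $L=4$ [BŁV].
- Rational product sets were treated in [BŁV, ŁM, M] under restrictions on the size or the cyclotomic divisors of the digit sets. The bound is $n^{-p}$ or $n^{-p/\log\log n}$, depending on the roots of the digit polynomials.
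- Marshall [M] obtained any $p<1/5$ for the four-corner set, and exponents up to $0.3407\ldots$ for special product sets whose digit polynomials have no unimodular roots.
- For general planar sets, the best bound is $\mathcal F_n\le Ce^{-c\sqrt{\log n}}$, due to Bond and Volberg [BV2].

Eroğlu [E] treats a special class of sets with dense rotations. Dąbrowski [D] proves much slower decay in the wider Ahlfors regular setting. The recent preprint [X], whose text I have not been able to consult, concerns uniform projection bounds for deterministic self-similar sets.

### New results

**Theorem 1.** *If $E$ is not contained in a line, there are $C,p>0$ such that $\mathcal F_n\le Cn^{-p}$ for all $n\ge1$.*

**Theorem 2.** *Let $O=I$.*

*(a) Let $A=A_1\times\dots\times A_d$, where $A_i\subset\{0,\dots,L-1\}$ and $\prod|A_i|=L$. Let $\mu_i$ be the largest multiplicity of a unimodular root of $\sum_{a\in A_i}z^a$, or $0$ if there is none. Then $\mathcal F_n\le C_pn^{-p}$ whenever*
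$$p<\min\Big\{\frac12,\ \min_{i:\,\mu_i>0}\frac{1-\log_L|A_i|}{2\mu_i}\Big\}.$$

*(b) For the gasket ($d=2$, $L=3$, $A$ non-collinear), $\mathcal F_n\le C_pn^{-p}$ for every $p<1/2$.*

Part (a) gives every $p<1/4$ for the four-corner set ($L=4$, $A_1=A_2=\{0,3\}$). It gives every $p<1/2$ for all product sets without unimodular roots. The expected optimal rate $n^{-1+\varepsilon}$, and systems with different linear parts, are not settled here.

### The idea

We use the Fourier framework of [NPV]. To find energy in a frequency band, one removes $k$ factors from a Riesz product, bounds what remains from below by Salem's positivity trick, and then restores the factors. Restoring $k$ consecutive factors can cost $e^{ck^2}$, because their zeros can pile up. This is the source of the $\sqrt{\log n}$ in [BV2].

The remedy resembles the proof of Turán's inequality in $L^q$ by Glazyrina and Révész [GR, §§5.3–5.4]. They discard the set where a polynomial is small, since it carries only a fraction of the integral. They then split the factors into two groups. One group forces growth, and Chebyshev's lemma shows that the $k$ factors in the other cost only $e^{O(k)}$.

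Proposition 6 establishes this principle for Riesz products: outside a set carrying little mass, $k$ factors cost only $e^{O(k)}$. Chebyshev's lemma itself does not apply, and two devices replace it. We choose the $k$ factors at widely separated scales, and we remove only a small fraction of each.

## 2. Notation and two lemmas

Constants $C,c>0$ may depend on the system and on the exponents $s,\eta,\varepsilon$. Intervals used as index sets consist of integers.

After a dilation, assume $|a|\le1/4$ for all $a\in A$. The maps $x\mapsto T(x+a)$ then send the unit ball into itself. Put $\Lambda=LO$ and $\theta_k=O^{-k}\theta$. For a word $u=(a_1,\dots,a_n)$ define
$$x_u=\sum_{k=1}^nT^ka_k,\qquad I_u=\theta\cdot x_u+[-L^{-n},L^{-n}].$$
These intervals are nested as the word is extended. Put
$$f_{n,\theta}=\sum_{|u|=n}\mathbf 1_{I_u},\qquad \ell_n(\theta)=\Big|\bigcup_{|u|=n}I_u\Big|.$$
Then $\int f_{n,\theta}=2$, $\ell_n\le2$, and $\mathcal F_n\le2\int\ell_n\,d\sigma$.

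We measure overlap in $\mathbb R^d$ by
$$\omega_n=L^{-n}\,\#\{(u,v):|u|=|v|=n,\ |x_u-x_v|\le L^{-n}\}.$$
Prefixing a common letter shows that $1\le\omega_n\le\omega_{n+1}$. Each counted pair has $|I_u\cap I_v|\ge L^{-n}$, so
$$\omega_n\le\|f_{n,\theta}\|_2^2\quad\text{for every }\theta.\tag{1}$$
Under the open set condition the points $T^{-n}x_u$ are uniformly separated, so $\omega_n$ is bounded. This covers the sets in Theorem 2.

Define
$$w(x)=\Big|\frac1L\sum_{a\in A}e^{ia\cdot x}\Big|^2,\qquad R_J(x)=\prod_{k\in J}Lw(\Lambda^kx).$$
We have $0\le w\le1$, $|\nabla w|\le1$ and $w(x)\ge1-|x|^2/8$. Hence
$$\prod_{k\ge0}w(\Lambda^{-k}x)\ge\tfrac12\qquad(|x|\le1).\tag{2}$$
For $F\ge0$, put $\|F\|_*=\sup_{y}\int_{|x-y|\le1}F(x)\,dx$.

**Lemma 3.** *If $J\subset[0,n)$, then $\|R_J\|_*\le C\omega_n$.*

*Proof.* We have $R_J=L^{-|J|}|\sum_\nu e^{i\nu\cdot x}|^2$, where $\nu$ runs over the $L^{|J|}$ sums $\sum_{k\in J}T^{-k}a_k$. Majorize the indicator of a unit ball by a translate of a fixed nonnegative Schwartz function with Fourier support in the unit ball. Expanding the square gives
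$$\|R_J\|_*\le CL^{-|J|}\#\{(\nu,\nu'):|\nu-\nu'|\le1\}.$$
By inserting equal digits at the positions outside $J$, each such pair extends in $L^{n-|J|}$ ways to a pair counted by $\omega_n$. ∎

For $0<s\le1/2$ and an integer $t\ge0$, put $V_t=(w+L^{-t})^{-s}$.

**Lemma 4.** *Let $J\subset[0,h)$ and $t\le h$, and let $F$ be $R_J$ or $V_tR_J$. For every $H\ge0$,*
$$\|F\cdot(H\circ\Lambda^h)\|_*\le C\|F\|_*\|H\|_*.$$

*Proof.* The frequencies of $R_J$ have length at most $L^h$. So $R_J$ is reproduced by convolution with $L^{hd}\chi(L^h\cdot)$ for a fixed Schwartz function $\chi$. Since $|\nabla w|\le1$, we also have $V_t(x)\le V_t(y)(1+L^h|x-y|)$. In both cases, therefore,
$$F(x)\le C\int F(y)\,L^{hd}(1+L^h|x-y|)^{-2d-2}\,dy.$$
If $|x-x_0|\le1$, then $1+|y-x_0|\le2(1+L^h|x-y|)$. Substituting $z=\Lambda^hx$ gives
$$\int_{|x-x_0|\le1}F(x)H(\Lambda^hx)\,dx\le C\int\frac{F(y)}{(1+|y-x_0|)^{d+1}}\int\frac{H(z)\,dz}{(1+|z-\Lambda^hy|)^{d+1}}\,dy.$$
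The right side is at most $C\|F\|_*\|H\|_*$. ∎

## 3. Small values of one factor

Call $s\in(0,1/2]$ **admissible** if
$$\|V_tR_{[1,t]}\|_*\le C\omega_{t+1}\qquad\text{for all }t\ge0.$$
We have $V_t\le L\sum_{i=0}^tL^{is}\mathbf 1_{\{w\le L^{-i}\}}$. So every $s\in(0,1/2]$ with $s<\alpha$ is admissible, provided that
$$\|\mathbf 1_{\{w\le\tau\}}R_{[1,t]}\|_*\le C\omega_{t+1}\tau^\alpha\qquad(L^{-t}\le\tau\le1).\tag{3}$$

Put $P_h(x)=\prod_{k=1}^hw(\Lambda^kx)$. For $0\le h\le t$ we have $R_{[1,t]}=L^hP_h\cdot(R_{[1,t-h]}\circ\Lambda^h)$. By Lemma 3, every cube $Q$ of side $L^{-h}$ satisfies
$$\int_QR_{[1,t]}\le C\omega_{t+1}L^{h(1-d)}\sup_QP_h.\tag{4}$$

**Proposition 5.** *If $A$ affinely spans $\mathbb R^d$, then some $s>0$ is admissible.*

*Proof.* Fix a unit ball $\mathbb B$. All constants below are independent of its centre.

*Step 1: $P_h$ is large on few cubes.* This is a form of the Erdős–Kahane argument. Choose a basis $b_1,\dots,b_d$ of $\mathbb R^d$ from $A-A$, and let $\mathcal Z$ be the lattice $\{x:b_i\cdot x\in2\pi\mathbb Z\text{ for all }i\}$. Since $1-w(x)\ge L^{-2}\sum_i(1-\cos (b_i\cdot x))$,
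$$w(x)\le\exp(-c\operatorname{dist}(x,\mathcal Z)^2).$$
Given $x$, let $z_k\in\mathcal Z$ be nearest to $\Lambda^kx$, at distance $e_k$. Then $|z_{k+1}-\Lambda z_k|\le e_{k+1}+Le_k$, so
$$P_h(x)\le\prod_{k=1}^{h-1}\exp(-c'|z_{k+1}-\Lambda z_k|^2).$$
As $q\to\infty$, $\sup_y\sum_{z\in\mathcal Z}e^{-c'q|z-y|^2}$ tends to $1$. Fix $q\ge2$ for which it is at most $L^{1/4}$.

For $h\ge1$, consider the closed grid cubes $Q$ of side $L^{-h}$ that meet $\mathbb B$. In each, choose a maximum point of $P_h$ and form its sequence $(z_1,\dots,z_h)$. There are $O(1)$ possibilities for $z_1$, and $z_h$ determines $Q$ up to $O(1)$ possibilities. Summing successively over $z_h,\dots,z_2$ gives
$$\sum_Q\sup_QP_h^q\le CL^{h/4}.\tag{5}$$

*Step 2: splitting the set of small values.* The operator $\prod_{\nu\in(A-A)\setminus\{0\}}(1+|\nu|^{-2}\Delta)$ sends $w$ to its constant term, which is at least $1/L$. So there are $k_0$ and $c_0>0$ such that at every point some derivative of $w$ of order at most $k_0$ has modulus at least $c_0$. Also, every derivative of $w$ is bounded.

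Put $\kappa=1/(4q)$ and $\tau_i=\tau^{\kappa^i}$. By Lemma 3 it suffices to prove (3) for small $\tau$, and in particular we assume $\tau_{k_0}<c_0$. If $w(x)\le\tau$, there is a least $i<k_0$ such that some derivative of order $i+1$ exceeds $\tau_{i+1}$ in modulus at $x$. Thus $\{w\le\tau\}$ is covered by boundedly many sets
$$Y=\{|g|\le\rho,\ |\partial_lg|\ge\rho^\kappa\},$$
where $g$ is a derivative of $w$ of order $i<k_0$ and $\rho=\tau_i$.

*Step 3: the mass of $Y$.* Choose $h$ with $L^{-h-1}<\rho\le L^{-h}$. Then $1\le h\le t$, because $\tau$ is small and $\rho\ge\tau\ge L^{-t}$.

Let $Y'$ be the union of the grid cubes of side $L^{-h}$ that meet $Y\cap\mathbb B$. On $Y'$ we have $|g|\le C\rho$ and $|\partial_lg|\ge\rho^\kappa/2$. On any segment of length $c\rho^\kappa$ that is parallel to the $l$-th axis and meets $Y'$, we have $|\partial_lg|\ge\rho^\kappa/4$. So $Y'$ occupies length at most $C\rho^{1-\kappa}$ of that segment. By Fubini, $|Y'|\le C\rho^{1-2\kappa}$, and $Y'$ consists of at most $CL^{h(d-1+2\kappa)}$ cubes.

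By (4), (5) and Hölder's inequality,
$$\int_{Y\cap\mathbb B}R_{[1,t]}\le C\omega_{t+1}L^{h(1-d)}L^{h(d-1+2\kappa)(1-1/q)}L^{h/(4q)}.$$
Since $d\ge2$, the total exponent of $L^h$ is at most $2\kappa-1/q+1/(4q)=-\kappa$. The integral is therefore at most $C\omega_{t+1}\rho^\kappa$. This proves (3) with $\alpha=\kappa^{k_0}$. ∎

## 4. A Chebyshev-type lemma for Riesz products

Fix an admissible $s$ and $0<\eta\le1$. For $0\le\beta\le1$, put $v_\beta=(1-\beta)w+\beta$. Given $\omega\ge1$, set
$$B=C_0\omega^2,\qquad\delta=\Big(\frac{\eta}{2LB}\Big)^{1/s},\tag{6}$$
where $C_0\ge1$ is a sufficiently large constant depending only on the system and $s$.

**Proposition 6.** *Let $j\ge1$ satisfy $\omega_j\le\omega$. Let $S$ be a set of integers such that the blocks $[k,k+t]$, $k\in S$, are disjoint and contained in $[0,j)$. Put*
$$\Phi=R_{[0,j)},\qquad \Psi=R_{[0,j)\setminus S}\prod_{k\in S}(Lv_\delta)\circ\Lambda^k,\qquad\Gamma=(1+\delta(L-1))^{|S|}.$$
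*Then for every $\lambda>0$,*
$$\|\Psi\mathbf 1_{\{\Psi>\lambda\Phi\}}\|_*\le B\,\Gamma^{1+s+\eta}\lambda^{-s}+2LB^2\,\Gamma\,|S|\,L^{-ts}.$$

*Proof.* We first show that for $D\subset S$ and $0\le\beta\le1$,
$$\Big\|R_{[0,j)\setminus S}\prod_{k\in D}V_t\circ\Lambda^k\prod_{k\in S\setminus D}(Lv_\beta)\circ\Lambda^k\Big\|_*\le B^{|D|+1}(1+\beta(L-1))^{|S\setminus D|}.\tag{7}$$
Expand each factor $Lv_\beta=(1-\beta)Lw+\beta L$. This gives a combination of functions $R_J\prod_{k\in D}V_t\circ\Lambda^k$, with nonnegative coefficients summing to $(1+\beta(L-1))^{|S\setminus D|}$. In each term, $J$ is disjoint from $D$ and contains $[k+1,k+t]$ for every $k\in D$.

Partition $[0,j)$ into the blocks $[k,k+t]$, $k\in D$, and at most $|D|+1$ remaining intervals. After rescaling, each block contributes $V_tR_{[1,t]}$. A remaining interval of length $h$ contributes some $R_{J'}$ with $J'\subset[0,h)$. Each of these functions has $\|\cdot\|_*\le C\omega$, by admissibility or by Lemma 3. Repeated use of Lemma 4 bounds the norm of the term by $(C\omega)^{2|D|+1}$. This is at most $B^{|D|+1}$ for large $C_0$, which proves (7).

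Now put $\tau=L^{-t}$, and let $X$ be the set where $w(\Lambda^kx)<\tau$ for some $k\in S$. We have $Lv_\delta\mathbf 1_{\{w<\tau\}}\le2L\tau^sV_t$. Applying (7) with $D=\{k\}$ and $\beta=\delta$, and summing over $k\in S$, gives
$$\|\Psi\mathbf 1_X\|_*\le2LB^2\Gamma|S|\tau^s.$$

Outside $X$ we have $\Psi=\Phi\prod_{k\in S}(v_\delta/w)\circ\Lambda^k$, and hence
$$\Psi\mathbf 1_{\{\Psi>\lambda\Phi\}}\le\lambda^{-s}R_{[0,j)\setminus S}\prod_{k\in S}(Lv_\delta^{1+s}w^{-s})\circ\Lambda^k.\tag{8}$$
For $y\ge0$, differentiation shows that $(1+y)^{1+s}\le1+(1+s)y+y^{1+s}$. Take $y=\delta(1-w)/w$ and multiply by $w$. Where $w\ge\tau$, this yields
$$v_\delta^{1+s}w^{-s}\le v_{(1+s)\delta}+\delta^{1+s}w^{-s}\le v_{(1+s)\delta}+2\delta^{1+s}V_t.$$
Insert this in (8), expand the product, and apply (7) with $\beta=(1+s)\delta\le1$. The contribution from outside $X$ is at most
$$\lambda^{-s}B\big(1+(1+s)\delta(L-1)+2LB\delta^{1+s}\big)^{|S|}.$$
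By (6), $2LB\delta^{1+s}=\eta\delta$. Bernoulli's inequality now bounds the bracket by $(1+\delta(L-1))^{1+s+\eta}$. ∎

## 5. Most projections have large overlap

**Proposition 7.** *Let $s$ be admissible and $\varepsilon>0$. For all integers $N\ge1$ and all $K\ge1$,*
$$\sigma\{\theta:\|f_{N,\theta}\|_2^2\le K\}\le C\,\omega_N^{4+4/s}N^\varepsilon(K/N)^s.$$

*Proof.* Call the set $\Theta$. We may assume $K\le N$. Put $M(\xi)=\prod_{k\ge1}w(\Lambda^{-k}\xi)$. For $|r|\le L^N$,
$$|\widehat{f_{N,\theta}}(r)|^2=\Big(\frac{2\sin(L^{-N}r)}{L^{-N}r}\Big)^2\prod_{k=1}^Nw(\Lambda^{-k}r\theta)\ge M(r\theta).$$
Plancherel's theorem gives
$$\int_{|r|\le L^N}M(r\theta)\,dr\le2\pi K\le7K\qquad(\theta\in\Theta).\tag{9}$$

*Parameters.* Take $\eta=\min(1,\varepsilon/2)$ and $\omega=\omega_N$ in (6), and let $t=\lceil\log_LN\rceil$. Let $k_1$ be the least integer with $\Gamma:=(1+\delta(L-1))^{k_1}\ge43K$. Then $\Gamma\le43LK$. Put
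$$S=\{i(t+1):0\le i<k_1\},\qquad m=k_1(t+1)\le C\omega_N^{2/s}\log^2(2N).$$
Since $B=C_0\omega_N^2$ and $K^\eta\le N^{\varepsilon/2}$, it suffices to prove
$$\sigma(\Theta)\le CB^2m^2K^{s+\eta}N^{-s}.\tag{10}$$
This is trivial if $m>N$. Otherwise let $\lambda=\lfloor N/m\rfloor$. For $j=m,2m,\dots,\lambda m$, let $\Phi_j,\Psi_j$ be the functions of Proposition 6, and put $Z_j=\Psi_j\mathbf 1_{\{\Psi_j>\lambda\Phi_j\}}$.

*A lower bound in every direction.* The function $\Psi_j$ is nonnegative. It is an exponential sum with nonnegative coefficients and constant term at least $\Gamma$. The function $(1-|r|)_+$ has integral $1$ and a nonnegative Fourier transform. Therefore
$$\int_{-1}^1\Psi_j(r\theta_j)\,dr\ge\int_{-1}^1(1-|r|)\Psi_j(r\theta_j)\,dr\ge\Gamma.\tag{11}$$

*An upper bound on $\Theta$.* By (2), $\Phi_j(r\theta_j)\le2L^jM(L^jr\theta)$ for $|r|\le1$. Since $S\subset[0,m)$, (2) also gives $\Psi_j(x)\le2\Phi_j(x)$ for $|x|\le L^{-m}$. Elsewhere we use $\Psi_j\le\lambda\Phi_j+Z_j$. For $\theta\in\Theta$, (9) and (11) give
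$$43K\le28K+2\lambda\int_{L^{j-m}<|r|\le L^j}M(r\theta)\,dr+\zeta_j(\theta),$$
where
$$\zeta_j(\theta)=\int_{L^{-m}<|r|\le1}Z_j(r\theta_j)\,dr.$$
The $\lambda$ frequency bands are disjoint, so by (9) the middle term has average at most $14K$ over $j$. Consequently
$$\frac1\lambda\sum_j\zeta_j(\theta)\ge K\qquad(\theta\in\Theta).\tag{12}$$

*The mean of $\zeta_j$.* By rotation invariance and polar coordinates,
$$\int\zeta_j\,d\sigma=c_d\int_{L^{-m}<|x|\le1}Z_j(x)|x|^{1-d}\,dx.$$
For $0\le l<m$, consider the shell $L^{-l-1}<|x|\le L^{-l}$ and write $x=\Lambda^{-l}y$. Let $\Phi',\Psi'$ be the functions of Proposition 6 for $j-l$ and $(S-l)\cap[0,\infty)$. The first $l$ factors of $\Psi_j$ are each at most $L$, and (2) controls the first $l$ factors of $\Phi_j$. Thus
$$\Psi_j(x)\le L^l\Psi'(y),\qquad\Phi_j(x)\ge\tfrac12L^l\Phi'(y).$$
The shell therefore contributes at most
$$CL^{l(d-1)}L^{-ld}L^l\,\|\Psi'\mathbf 1_{\{\Psi'>\lambda\Phi'/2\}}\|_*.$$
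The powers of $L^l$ cancel. Applying Proposition 6 and summing over $l$, we obtain
$$\int\zeta_j\,d\sigma\le CmB^2\big(K^{1+s+\eta}\lambda^{-s}+KmN^{-s}\big).$$
Since $\lambda\ge N/(2m)$, (12) and Markov's inequality give (10). ∎

## 6. From overlap to small projections

The next lemma is a version of the propagation argument of [NPV], which was sharpened in [M]. We include a proof that allows a rotation.

**Lemma 8.** *Let $K\ge2$, $N\ge1$, $b=\lceil60L^2K\log K\rceil$ and $n\ge2Nb$. Then*
$$\sigma\{\ell_n>17/K\}\le2\,\sigma(\Theta),\qquad\text{where }\Theta=\{\theta:\|f_{N,\theta}\|_2^2\le4K\}.$$

*Proof.* Fix a direction $\theta$. Call a half-open $L$-adic interval of length $L^{-k}$, $0\le k\le N$, *heavy* if it meets $I_u$ for more than $K$ words $u$ of length $k$. No interval of length $1$ is heavy. By passing to its parent, we see that a maximal heavy interval meets $I_u$ for at most $LK$ such words. Let $U(\theta)$ be the union of the maximal heavy intervals.

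*Step 1: if $\theta\notin\Theta$, then $|U(\theta_i)|>1/(2L^2K^2)$ for some $0\le i\le N$.*

Suppose there is no such $i$, and let $H=\max_{0\le i\le N}\|f_{N-i,\theta_i}\|_2^2$. Let $J$ be a maximal heavy interval for $\theta_i$, of length $L^{-k}$ with $k\le N-i$. On $J$, the function $f_{N-i,\theta_i}$ is a sum of at most $LK$ translates of $f_{N-i-k,\theta_{i+k}}(L^k\cdot)$. Its square thus has integral at most $(LK)^2|J|H$ over $J$.

Outside these intervals, $f_{N-i,\theta_i}\le K$. It follows that $H\le2K+H/2$. Hence $H\le4K$ and $\theta\in\Theta$.

*Step 2: contraction.* Put $y_k(\theta)=(\ell_k(\theta)-15/K)_+$. By self-similarity and subadditivity of length,
$$y_{k+i}(\theta)\le y_k(\theta_i).\tag{13}$$
Suppose $|U(\theta)|>1/(2L^2K^2)$. Let $U'$ be the union of the closed concentric dilates $5J$ of the maximal heavy intervals. Let $\gamma$ be the proportion of words $u$ of length $N$ with $I_u\subset U'$.

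Each $5J$ contains $I_u$ for a proportion at least $K|J|$ of the words of length $N$. By the Vitali covering lemma, some disjoint subfamily of the $5J$ has total length at least $|U'|/3$. Therefore
$$\gamma\ge K|U'|/15\ge\gamma_0:=1/(30L^2K).$$
Covering the descendants of these words by $U'$, and treating the other words separately, gives
$$\ell_{k+N}(\theta)\le|U'|+(1-\gamma)\ell_k(\theta_N)\le15\gamma/K+(1-\gamma)\ell_k(\theta_N).$$
Thus $y_{k+N}(\theta)\le(1-\gamma_0)y_k(\theta_N)$. Apply this at the direction $\theta_i$ from Step 1, and use (13) before and after. We obtain
$$y_{k+2N}(\theta)\le(1-\gamma_0)y_k(\theta_{2N})\qquad(\theta\notin\Theta,\ k\ge0).\tag{14}$$

*Step 3: iteration.* By Markov's inequality, outside a set of measure at most $2\sigma(\Theta)$, at least half of the directions $\theta_{2Ni}$, $0\le i<b$, lie outside $\Theta$. For such $\theta$, (13) and (14) give $y_n(\theta)\le2e^{-\gamma_0b/2}\le2/K$. ∎

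## 7. Proofs of the theorems

It suffices to consider large $n$. For $2\le K\le\sqrt n$, take $b$ as in Lemma 8 and $N=\lfloor n/(2b)\rfloor$. Then
$$n\ge N\ge cn/(K\log n).\tag{15}$$

### Proof of Theorem 1

The assertion is equivalent to $\operatorname{Fav}(E(r))\le C(\log(1/r))^{-p}$ for small $r$. It is therefore unaffected by translating or dilating $E$, or by iterating the system.

The affine hull $W$ of $E$ is invariant under the similarities and has dimension at least two. Translate it to contain $0$. On $W$, projection in a direction $\theta$ is a contraction of projection in the direction of the $W$-component of $\theta$. That direction is uniformly distributed in $W$. Contracting a subset of $\mathbb R$ does not increase the length of its $r$-neighbourhood, so we may assume $W=\mathbb R^d$.

The sets $\{x_u:|u|=k\}$ converge to $E$, so they affinely span $\mathbb R^d$ for large $k$. Passing to the $k$-th iterate, we may assume that $A$ does too. Proposition 5 then provides an admissible $s$.

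If the set $\Theta$ in Lemma 8 is nonempty, then $\omega_N\le4K$ by (1). So in all cases Proposition 7, with $\varepsilon=s/2$, gives
$$\sigma(\Theta)\le CK^{5+4/s}N^{-s/2}.$$
Take $K=n^p$ with $p=s/(24+16/s)$. By (15), $N\ge\sqrt n$ for large $n$. Lemma 8 now yields
$$\mathcal F_n\le2\int\ell_n\,d\sigma\le\frac{34}K+CK^{5+4/s}n^{-s/4}\le Cn^{-p}.\qquad∎$$

### Proof of Theorem 2

Here $\omega_n$ is bounded. If $s$ is admissible, then Proposition 7, Lemma 8 and (15) give
$$\sigma\{\ell_n>17/K\}\le Cn^{2\varepsilon}(K^2/n)^s\qquad(2\le K\le\sqrt n).$$
Sum over the powers of two $K$ in this range. Since $s\le1/2$,
$$\mathcal F_n\le Cn^{-1/2}+Cn^{2\varepsilon-s}\sum_KK^{2s-1}\le Cn^{3\varepsilon-s}.$$
It remains to show that every positive $s$ below the stated threshold is admissible. Boundedness of $\|V_tR_{[1,t]}\|_*$ is unaffected by dilating $A$, so in (a) we may use the integer digits.

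(a) Put
$$w_i(y)=\frac1{|A_i|^2}\Big|\sum_{a\in A_i}e^{iay}\Big|^2,\qquad \rho_{i,t}(y)=\prod_{k=1}^t|A_i|\,w_i(L^ky).$$
Then $w(x)=\prod_iw_i(x_i)$ and $R_{[1,t]}(x)=\prod_i\rho_{i,t}(x_i)$.

For any $h\ge0$, the factors of $\rho_{i,t}$ with $k\le h$ have product at most $|A_i|^h$. The product of the remaining factors has period $2\pi L^{-h}$, and it has mean $1$ by uniqueness of base-$L$ expansions. So the integral of $\rho_{i,t}$ over any interval of length $r\le1$ is at most $Cr^{1-\log_L|A_i|}$, uniformly in $t$.

The function $w_i$ has finitely many zeros per period, each of order at most $2\mu_i$. A dyadic decomposition around them shows that $\int_0^{2\pi}w_i^{-s}\rho_{i,t}$ is bounded in $t$ whenever $\mu_i=0$ or $2\mu_is<1-\log_L|A_i|$. Since $V_t\le w^{-s}$, multiplying over $i$ proves admissibility.

(b) In suitable linear coordinates, $w=|1+e^{iy_1}+e^{iy_2}|^2/9$. Modulo $2\pi$, its zeros are $\pm(2\pi/3,-2\pi/3)$. At both, the real differential of $1+e^{iy_1}+e^{iy_2}$ is invertible.

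Hence, for $3^{-t}\le\tau\le1$, the part of $\{w\le\tau\}$ in a unit ball is covered by boundedly many squares of side $3^{-h}$, where $3^{-h-1}<\sqrt\tau\le3^{-h}$. By (4), each square carries mass at most $C3^{-h}\le C\sqrt\tau$. So (3) holds with $\alpha=1/2$, and every $s<1/2$ is admissible. ∎
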